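\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inp}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ai}{Ai}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Neumann traces and resonance free regions]{Neumann traces and resonance free regions for boundaries with higher order glancing}
\author{Claude}
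\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal exponent in the $L^2$ estimate for boundary values of Neumann quasimodes on every compact Riemannian manifold with smooth boundary. If the boundary is weakly concave and its maximal order of contact with geodesics is $\sigma$, the exponent is $\sigma/(4\sigma+2)$. This fills the gap between the cases treated by Tataru. For a smooth convex obstacle in $\R^n$ with finite contact order $\sigma$, we obtain the exact order of the Neumann-to-Dirichlet map and a resonance free region of width $|\lambda|^{1/(2\sigma+1)}$. The proofs pass to a dissipative problem and average the curvature along boundary geodesics, over a time fixed by the order of contact.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $(M,g)$ be a compact Riemannian manifold of dimension $n\ge2$ with smooth nonempty boundary $\Sigma$, and let $\nu$ be the unit normal pointing into $M$. A function $u\in H^2(M)$ is called a Neumann quasimode with parameter $h\in(0,1]$ if
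\begin{equation}\label{p:quasimode}
\partial_\nu u|_\Sigma=0,\qquad \|u\|_{L^2(M)}+h^{-1}\|(h^2\Delta_g+1)u\|_{L^2(M)}\le1 .
\end{equation}
This article asks how large $\|u\|_{L^2(\Sigma)}$ can be as $h\to0$, and how the answer depends on the shape of $\Sigma$.

The question comes from the regularity theory of the wave equation with Neumann data, developed by Lasiecka-Triggiani \cite{LT90} and Tataru \cite{Tat98}. The same exponent enters boundary control (see Paunonen-Seifert-Vanspranghe \cite{PSV24}) and the study of boundary values of eigenfunctions (see Hassell-Zelditch \cite{HZ04} and Barnett-Hassell-Tacy \cite{BHT18}). For hypersurfaces in the interior, where no reflection occurs, we refer to Burq-G\'erard-Tzvetkov \cite{BGT07}, Hu \cite{Hu09}, Hassell-Tacy \cite{HT12} and Oh-Ryu \cite{OR24}.

\subsubsection*{Boundary traces of Neumann quasimodes}
Near $\Sigma$ we write $g=dr^2+g_r$, where $r$ is the distance to $\Sigma$. Set
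\[
L=\tfrac12\partial_rg_r|_{r=0},\qquad \kappa(y,\eta)=L(g_0^{-1}\eta,g_0^{-1}\eta),\quad (y,\eta)\in T^*\Sigma .
\]
We call $\Sigma$ weakly concave if $\kappa\ge0$. Thus the exterior of a convex body has weakly concave boundary, whereas $\kappa=-|\eta|^2$ for the unit ball. Applied to $e^{it/h}u$, the trace theorems of Tataru give the following.

\begin{thm}[\cite{Tat98}]\label{thm:tataru}
Every Neumann quasimode satisfies $\|u\|_{L^2(\Sigma)}\lesssim h^{-1/3}$. The exponent $1/3$ can be replaced by $1/4$ if the boundary is flat, and by $1/6$ if $\kappa>0$ on $S^*\Sigma$.
\end{thm}

This leaves out the boundaries which are weakly concave without being flat or strictly concave. An example is the complement of $\{x_1^4+\dots+x_n^4<1\}$ in a large flat torus. To our knowledge, $h^{-1/3}$ has remained the best available bound for this class.

Let $\Phi_t$ be the geodesic flow of $(\Sigma,g_0)$ on $S^*\Sigma$. We define
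\[
\sigma(\varpi)=1+\inf\big\{j\ge0:\ \partial_t^j\kappa(\Phi_t\varpi)|_{t=0}\ne0\big\},\qquad \sigma=\sup_{\varpi\in S^*\Sigma}\sigma(\varpi).
\]
Geometrically, $\sigma(\varpi)$ is the order of contact between $\Sigma$ and the geodesic tangent to it at $\varpi$, in any extension of $M$ (see \cite[Section 24.3]{Hor85}). In the example above, $\sigma=3$. Let
\[
\rho=\begin{cases}
\frac{\sigma}{4\sigma+2}, & \text{if $\kappa\ge0$ and $\sigma<\infty$},\\[2pt]
\frac14, & \text{if $\kappa\ge0$ and $\sigma=\infty$},\\[2pt]
\frac13, & \text{if $\kappa<0$ at some point of $S^*\Sigma$}.
\end{cases}
\]
We write $\Delta_N$ for the Neumann Laplacian and $\Pi_\lambda=\mathbf 1_{[\lambda-1,\lambda)}(\sqrt{-\Delta_N})$. Our first result covers all smooth boundaries.

\begin{thm}\label{thm:main}
There is a constant $C=C(M,g)$ such that every Neumann quasimode satisfies
\begin{equation}\label{e:main}
\|u\|_{L^2(\Sigma)}\le Ch^{-\rho}.
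\end{equation}
In particular,
\begin{equation}\label{e:cluster}
\|\Pi_\lambda\|_{L^2(M)\to L^2(\Sigma)}\lesssim\lambda^{\rho},\qquad\lambda\ge1 .
\end{equation}
For every $(M,g)$, both estimates fail if $\rho$ is replaced by a smaller number.
\end{thm}

\begin{rem}
The new part of Theorem \ref{thm:main} is the weakly concave case. When $\kappa$ takes a negative value, the upper bound is Tataru's, and the lower bound comes from the classical whispering gallery modes. The exponent $\sigma/(4\sigma+2)$ is the one which Oh-Ryu \cite{OR24} found for curves in a surface without boundary. It also occurs in Comech's work \cite{Com99} on one-sided folds.
\end{rem}

\begin{cor}\label{cor:wave}
The estimate
\[
\|e^{it\sqrt{-\Delta_N}}F\|_{L^2((0,1)\times\Sigma)}\lesssim\|(1-\Delta_N)^{s/2}F\|_{L^2(M)}
\]
holds if and only if $s\ge\rho$.
\end{cor}

Indeed, multiply the wave by a Schwartz function of $t$ which does not vanish on $[0,1]$ and has compactly supported Fourier transform. Plancherel's theorem in $t$ and \eqref{e:cluster} then give the estimate with $s=\rho$. Conversely, let $0\le\phi\in C_c^\infty((0,1))$, $\phi\ne0$. Since $|\widehat\phi|\gtrsim1$ on $[-1,1]$, we have $\Pi_\lambda F=\int\phi(t)e^{it(\sqrt{-\Delta_N}-\lambda)}F'\,dt$ for some $F'=\Pi_\lambda F'$ with $\|F'\|_2\lesssim\|F\|_2$. So the estimate with exponent $s$ implies \eqref{e:cluster} with exponent $s$.

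\subsubsection*{Scattering by convex obstacles}
Now let $\mathcal O\subset\R^n$ be a bounded convex open set with smooth boundary $\Sigma$, and let $\Omega=\R^n\setminus\overline{\mathcal O}$. We define $\nu,\kappa,\sigma,\rho$ with $\Omega$ in place of $M$, so that $\kappa\ge0$.

Let $R_0(\lambda)$ be the free outgoing resolvent, continued to $|\arg\lambda|\le\pi/8$. A solution $u\in C^\infty(\overline\Omega)$ of $(\Delta+\lambda^2)u=0$ is outgoing if $u=R_0(\lambda)F$ near infinity for some compactly supported $F$. We consider the boundary conditions
\begin{equation}\label{i:bc}
u|_\Sigma=0\qquad\text{or}\qquad(\partial_\nu u-\alpha u)|_\Sigma=0,\quad\alpha\in C^\infty(\Sigma;\C).
\end{equation}
The number $\lambda$ is a resonance if a nonzero outgoing solution satisfies the boundary condition; see \cite{DZ19}. Away from the Neumann resonances, the Neumann-to-Dirichlet map $\mathcal N(\lambda)$ sends $-\partial_\nu u|_\Sigma$ to $u|_\Sigma$ for outgoing $u$.

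If the curvature is strictly positive, there is a resonance free region of width $|\lambda|^{1/3}$. This is due to Harg\'e-Lebeau \cite{HL94} and Sj\"ostrand-Zworski \cite{SZ95}, and to Jin \cite{Jin14} for Robin conditions. Bardos-Lebeau-Rauch \cite{BLR87} proved the same for analytic nontrapping obstacles. For obstacles which are merely $C^\infty$ and whose curvature vanishes somewhere, we are aware only of the logarithmic regions that follow from Melrose-Sj\"ostrand \cite{MS82} and Vainberg \cite{Vai89}. As for $\mathcal N(\lambda)$ on the real axis, Baskin-Spence-Wunsch \cite{BSW16} showed that its norm is $O(\lambda^{-1/3})$ for nontrapping obstacles and $O(\lambda^{-2/3})$ for strictly positive curvature.

Our second result reads as follows. We interpret $1/(2\sigma+1)$ as $0$ when $\sigma=\infty$, and norms are taken on $L^2(\Sigma)$.

\begin{thm}\label{thm:obstacle}
Fix a smooth convex obstacle and one of the conditions \eqref{i:bc}. There are $c,C>0$ for which the following hold.
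\begin{enumerate}
\item[i)] There is no resonance in
\[
\mathcal R=\big\{\re\lambda\ge C,\ |\im\lambda|\le c(\re\lambda)^{\frac1{2\sigma+1}}\big\}.
\]
\item[ii)] We have $\|\mathcal N(\lambda)\|\le C|\lambda|^{2\rho-1}$ on $\mathcal R$.
\item[iii)] For real $\lambda\ge C$, we have $\|\mathcal N(\lambda)\|\ge c\lambda^{2\rho-1}$ if $\sigma<\infty$. If $\sigma=\infty$, then $\|\mathcal N(\lambda)\|\ge c_s\lambda^{-s}$ for every $s>1/2$.
\item[iv)] If $\sigma<\infty$ and $\frac1{2\sigma+1}<a<1$, there is no $C'$ such that $\mathcal N(\lambda)$ is holomorphic, with norm at most $|\lambda|^{C'}$, on $\{\re\lambda\ge C',\ |\im\lambda|\le(\re\lambda)^a\}$.
\end{enumerate}
\end{thm}

\begin{rem}
By \textit{iv)}, the exponent in \textit{i)} is optimal for regions on which polynomial bounds hold. We do not show that resonances occur near the edge of $\mathcal R$, and by \cite{BLR87} this cannot be true for every obstacle. When $\sigma=\infty$, part \textit{i)} is weaker than the known logarithmic region, and the new statements are \textit{ii)} and \textit{iii)}.
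\end{rem}

\subsubsection*{Our strategy}
We take the guiding idea from Oh-Ryu \cite{OR24}. They reduce the restriction estimate to a resolvent estimate at distance $h$ from the real axis, and they observe that the order of contact singles out the time $\delta=h^{1/(2\sigma+1)}$. For shorter times a wave packet cannot distinguish the curve from a geodesic. For longer times the separation of the two is described by a nondegenerate polynomial. They exploit this through the kernel of the propagator. No such kernel is available near higher order glancing points of a boundary, so we express the idea through quadratic forms.

The first step replaces the Neumann problem by a dissipative one. Its damping is at least $\xi_r^2+r\kappa$, where $\xi_r$ is the normal frequency. For obstacles we use complex scaling up to the boundary, as in \cite{HL94,SZ95}. A smooth metric cannot be scaled in this way. There we switch the damping on gradually and control the Neumann-to-Dirichlet map by a differential inequality, in the manner of Mourre \cite{Mou81} and Boutet de Monvel-Kazantseva-M\u antoiu \cite{BKM96}. Both reductions are carried out in Section \ref{sec:upper}.

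The second step deals with the zeros of $\kappa$. The polynomial description shows that $\kappa\gtrsim\delta^{\sigma-1}$ on half of every boundary geodesic of length $\delta$. In Section \ref{sec:coercive} we turn this into a coercive estimate by averaging along $\Phi_t$, a device from the theory of damped waves (see \cite{Sjo00}). The lower bounds are proved in Section \ref{sec:optimal}.

\subsubsection*{Notations}
We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $h$ and of the functions being estimated, and $A\sim B$ if also $B\lesssim A$. The parameter $h$ is always small. By $\|\cdot\|_\Sigma$ we denote the norm of $L^2(\Sigma)$, and by $\|\cdot\|$ the $L^2$ norm on the ambient space or an operator norm. Symmetric forms are extended complex bilinearly, and we put $\mathsf k(\xi)=\mathsf k(\xi,\xi)$. Covectors near $\Sigma$ are written $\xi=\xi_r\,dr+\eta$ with $\eta\in T^*\Sigma$.

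\section{Order of contact and dissipative problems}\label{sec:contact}

In Sections \ref{sec:contact}--\ref{sec:coercive} we assume that $\kappa\ge0$. The present section fixes the scales and states the estimate from which all our upper bounds follow.

\subsection{The time scale}
We call $\Sigma$ \emph{admissible} if $\sigma<\infty$ or if $\Sigma$ bounds a convex obstacle. For admissible $\Sigma$ we set
\[
(\delta,\eps)=\begin{cases}
\big(h^{\frac1{2\sigma+1}},\,h^{\frac{\sigma-1}{2\sigma+1}}\big), & \sigma<\infty,\\
(2\operatorname{diam}\mathcal O,\,1), & \sigma=\infty,
\end{cases}
\qquad \mu=(h/\delta)^{\frac12},\qquad w=h/\mu .
\]
Then $\mu\sim h^{2\rho}$ and $w\sim h^{1-2\rho}$. Moreover,
\begin{equation}\label{e:scales}
h\lesssim\mu^2\lesssim w\eps,\qquad h^{1/2}/\eps\to0\quad\text{as }h\to0 .
\end{equation}
Let $\beta(s)=s/(1+s)$.

\begin{lem}\label{lem:average}
If $\Sigma$ is admissible, then there is $c>0$ such that
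\[
\int_0^1\beta\big(\eps^{-1}\kappa(\Phi_{\delta s}\varpi)\big)\,ds\ge c,\qquad\varpi\in S^*\Sigma .
\]
\end{lem}

\begin{proof}
Let $\sigma<\infty$. By compactness, $\max_{j<\sigma}|\partial_t^j\kappa(\Phi_t\varpi)|\gtrsim1$. Since $\eps=\delta^{\sigma-1}$, Taylor's theorem gives
\[
\eps^{-1}\kappa(\Phi_{\delta s}\varpi)=P(s)+O(\delta),\qquad 0\le s\le1,
\]
where $P$ is a polynomial of degree less than $\sigma$ having a coefficient of modulus $\gtrsim1$. Such a polynomial satisfies $|P|\gtrsim1$ on a subset of $[0,1]$ of measure at least $1/2$. As $\kappa\ge0$, the claim follows.

Let $\sigma=\infty$. A boundary geodesic along which $\kappa$ vanishes is a straight segment, so its length is less than $\delta$. The integral is therefore positive. It is continuous in $\varpi$ and independent of $h$, which proves the claim.
\end{proof}

\subsection{Dissipative problems}
Let $N=\Sigma\times[0,\infty)$ carry a metric $\tilde g=dr^2+\tilde g_r$ with $\tilde g_0=g_0$. Let $T$ be a smooth complex symmetric form on $T^*N$, and let $J$ be a smooth complex function with a smooth logarithm. Put $\mathsf D=-\im T$.

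\begin{defn}\label{def:diss}
The pair $(T,J)$ is dissipative if $T$, $\log J$ and their covariant derivatives of order at most two are bounded, and if for some $r_0>0$ and all real covectors,
\begin{align}
\mathsf D(\xi)&\gtrsim\xi_r^2+r\kappa(y,\eta), && r\le3r_0,\label{a:1}\\
|T(\xi,\xi')-g_0^{-1}(\eta,\eta')|&\lesssim\mathsf D(\xi)^{\frac12}\mathsf D(\xi')^{\frac12}, && r\le3r_0,\label{a:2}\\
\mathsf D(\xi)&\gtrsim|\xi|^2, && r\ge r_0.\label{a:3}
\end{align}
\end{defn}

For $z\in\C$ we define
\[
\mathfrak a(u,v)=\int_N\big(h^2T(du,dv)-zuv\big)J\,d\vol,\qquad
\mathcal D(u)=h^2\int_N\mathsf D(du,d\bar u)\,d\vol .
\]

\begin{prop}\label{prop:main}
Let $(T,J)$ be dissipative. Suppose that $u\in H^1(N)$ and $f\in L^2(\Sigma)$ satisfy
\begin{equation}\label{i:weak}
\mathfrak a(u,v)=h^2\int_\Sigma fv\,dS,\qquad v\in H^1(N).
\end{equation}
\begin{enumerate}
\item[i)] If $h\le\im z\le1$, then $\|u\|_\Sigma\lesssim h(\im z)^{-1/2}\|f\|_\Sigma$.
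\item[ii)] If $\Sigma$ is admissible, there is $c_0>0$ such that, for $|z-1|\le c_0\mu^2$,
\begin{equation}\label{e:coercive}
h\mu\|u\|_\Sigma^2+\mathcal D(u)+\mu^2\|u\|^2\lesssim h^2\|f\|_\Sigma\|u\|_\Sigma .
\end{equation}
In particular, $\|u\|_\Sigma\lesssim w\|f\|_\Sigma$.
\end{enumerate}
\end{prop}

The proof is postponed to Section \ref{sec:coercive}.

\section{Proof of the upper bounds}\label{sec:upper}

In this section we assume Proposition \ref{prop:main}, and deduce \eqref{e:main} together with parts \textit{i)} and \textit{ii)} of Theorem \ref{thm:obstacle}.

\subsection{A model with a convex function}
Weak concavity of $\Sigma$ does not make the distance to $\Sigma$ convex. We repair this near a given boundary point, changing the metric away from that point.

\begin{lem}\label{lem:model}
Let $y_0\in\Sigma$. There are a metric $\tilde g$ on $N$, equal to $g$ near $(y_0,0)$, and a real vector field $V$ with the following properties. Put $\mathsf B=-\mathcal L_V\tilde g^{-1}$.
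\begin{enumerate}
\item[i)] The pair $(\tilde g^{-1}-i\mathsf B,1)$ is dissipative.
\item[ii)] $|(\mathcal L_V\mathsf B)(\xi)|\lesssim\mathsf B(\xi)$.
\item[iii)] $|V|\lesssim r$, and $\dv V$ and $d(\dv V)$ are bounded.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $C_0$ such that $\partial_rg_r\ge2L-C_0rg_0$ for small $r$. Fix smooth nondecreasing functions $\phi,\tau$ on $[0,\infty)$ with
\[
\phi=0\text{ on }[0,\tfrac14],\quad\phi(s)=\log4s\text{ on }[1,\infty),\quad\tau(s)=s\text{ on }[0,1],
\]
and with $\tau$ constant on $[2,\infty)$.

Let $\Lambda$ be a large constant. Take $\Theta\in C^\infty(\Sigma;[1,2])$ equal to $1+\Lambda\dist(y,y_0)^2$ on a ball $\mathcal U$ about $y_0$. We choose $\mathcal U$ so small that $\nabla^2\Theta\ge\Lambda g_0$ and $|d\Theta|\le1$ on it. Take $\omega\in C^\infty(\Sigma;[0,1])$ equal to $0$ near $y_0$ and to $1$ outside $\mathcal U$. Finally, for small $r_1>0$, set
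\[
\hat g_r=(g_s+2s\omega g_0)\big|_{s=r_1\tau(r/r_1)},\quad
\tilde g_r=e^{2\phi(r/r_1)}\hat g_r,\quad F=\tfrac12r^2\Theta,\quad V=\nabla_{\tilde g}F .
\]
Then $\tilde g=g$ where $r\le r_1/4$ and $\omega=0$. For $r\ge2r_1$ the metric is conic and $F$ is homogeneous of degree two. This gives \textit{iii)} and the boundedness conditions of Definition \ref{def:diss}.

Let a prime denote $\partial_r$. On a tangent vector $(\dot y,\dot r)$, the form $\Hess F$ equals
\[
\Theta\dot r^2+2\dot r\,d\Theta\big(r\dot y-\tfrac14r^2\tilde g_r^{-1}\tilde g_r'\dot y\big)
+\tfrac12r^2\nabla^2_{\hat g_r}\Theta(\dot y)+\tfrac12r\Theta\,\tilde g_r'(\dot y).
\]
For small $r_1$, the norm of $r\tilde g_r^{-1}\tilde g_r'$ is bounded by a constant depending only on $\phi$. So the second term is at most $C_1r|d\Theta||\dot r||\dot y|$ in modulus, where norms refer to $g_0$ and $C_1$ depends only on $\phi$. Also $\nabla^2_{\hat g_r}\Theta\ge\nabla^2\Theta-g_0$ for small $r_1$. Hence
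\[
\Hess F\ge\tfrac12dr^2+\tfrac12r^2\big(\nabla^2\Theta-(C_1^2|d\Theta|^2+1)g_0\big)+\tfrac12r\Theta\,\tilde g_r' .
\]
Put $\tilde L=L+\omega g_0$ and choose $\Lambda=C_1^2+32C_0+2$. For $r\le r_1$ we have $1\le\Theta e^{2\phi}\le32$, and thus $\Theta\tilde g_r'\ge2\tilde L-32C_0rg_0$. Over $\mathcal U$, the choice of $\Lambda$ now gives
\begin{equation}\label{e:hess}
\Hess F\ge\tfrac12\big(dr^2+r\tilde L+r^2g_0\big),\qquad r\le r_1 .
\end{equation}
Outside $\mathcal U$ we have $\tilde L\ge g_0$, so \eqref{e:hess} holds there too if $r_1$ is small. For $r\ge r_1$ we have $r\tilde g_r'\ge\tilde g_r\gtrsim(r/r_1)^2g_0$. This dominates the terms $O(r^2)g_0$, and so $\Hess F\gtrsim\tilde g$.

We have $\mathsf B(\xi)=2\Hess F(\tilde g^{-1}\xi)$. It follows that $\mathsf B(\xi)\gtrsim|\xi|^2$ away from $r=0$. Let $\tilde\kappa=\kappa+\omega|\eta|^2$. Since $\tilde g_r^{-1}=g_0^{-1}+O(r)$, \eqref{e:hess} gives
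\[
\mathsf B(\xi)\gtrsim\mathsf q(\xi):=\xi_r^2+r\tilde\kappa(y,\eta)+r^2|\eta|^2\qquad\text{near }r=0 .
\]
This proves \eqref{a:1} and \eqref{a:3}, with $r_0$ small.

Let $\mathscr T$ be the space of quadratic forms
\[
\alpha_1\xi_r^2+r\xi_r\ell(\eta)+r\alpha_2\tilde\kappa(y,\eta)+r^2\mathsf k(\eta)
\]
with smooth coefficients, where $\ell$ is linear and $\mathsf k$ is quadratic. Near $r=0$, each of them is $O(\mathsf q)$. On quadratic forms, $\mathcal L_V$ acts as the Hamilton field $H$ of $\xi(V)=r\Theta\xi_r+O(r^2)\eta$. In local coordinates,
\[
Hr=r\Theta,\quad Hy=O(r^2),\quad H\xi_r=-\Theta\xi_r+O(r)\eta,\quad H\eta=O(r)\xi_r+O(r^2)\eta .
\]
Therefore $\mathcal L_V\mathscr T\subset\mathscr T$ and $\mathcal L_Vg_0^{-1}\in\mathscr T$. As $\tilde g^{-1}-g_0^{-1}\in\mathscr T$, the forms $\mathsf B$ and $\mathcal L_V\mathsf B$ belong to $\mathscr T$ as well. This proves \eqref{a:2}, and \textit{ii)} near $r=0$. Elsewhere \textit{ii)} follows from $\mathsf B(\xi)\gtrsim|\xi|^2$.
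\end{proof}

\subsection{Switching on the damping}
Fix the model of Lemma \ref{lem:model}, and let $z=1+ih$. For $0\le t\le1$, let $\mathfrak a_t$ be the form $\mathfrak a$ with $J=1$ and $T=T_t:=\tilde g^{-1}-it\mathsf B$. Let $\mathcal D$ be the quantity attached to $T_1$. Then
\[
\re\mathfrak a_t(u,\bar u)=\|h\,du\|^2-\|u\|^2,\qquad-\im\mathfrak a_t(u,\bar u)=t\mathcal D(u)+h\|u\|^2 .
\]
By the Lax-Milgram lemma, \eqref{i:weak} for $\mathfrak a_t$ has a unique solution $u=u_t^f$, which is $C^1$ in $t$. Put $\mathcal N_tf=u_t^f|_\Sigma$ and $\mathfrak n(t)=\|\mathcal N_t\|$. Taking $v=\bar u$ in \eqref{i:weak}, we obtain
\begin{equation}\label{e:energy}
t\mathcal D(u)+h\|u\|^2+h\|h\,du\|^2\lesssim h^2\mathfrak n(t)\|f\|_\Sigma^2 .
\end{equation}

\begin{lem}\label{lem:gronwall}
We have $\mathfrak n(0)\lesssim\mathfrak n(1)$.
\end{lem}

\begin{proof}
Let $f,f'$ be smooth with $\|f\|_\Sigma=\|f'\|_\Sigma=1$, and write $u=u_t^f$, $u'=u_t^{f'}$. These functions are smooth up to $\Sigma$ by elliptic regularity. Differentiating \eqref{i:weak} in $t$ and using the symmetry of $\mathfrak a_t$, we get
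\begin{equation}\label{i:derivative}
h^2\int_\Sigma f'\,\partial_t\mathcal N_tf\,dS=\mathfrak a_t(\partial_tu,u')=ih^2\int_N\mathsf B(du,du')\,d\vol .
\end{equation}

Let $e=h^2T_t(du,du')-zuu'$, and let $W$ be a compactly supported vector field vanishing on $\Sigma$. Since $Wu$ and $Wu'$ vanish on $\Sigma$, we have $\mathfrak a_t(Wu,u')=\mathfrak a_t(u,Wu')=0$. Hence the identity $\int\dv(eW)\,d\vol=0$ becomes
\[
h^2\int_N(\mathcal L_WT_t)(du,du')\,d\vol+\int_Ne\,\dv W\,d\vol=0 .
\]
Take $W=\chi(r/R)V$, with $\chi\in C_c^\infty(\R)$ equal to $1$ near $0$, and let $R\to\infty$. By $|V|\lesssim r$ and dominated convergence, the same identity holds for $V$.

Testing the equation for $u$ with $u'\dv V$ gives
\[
\int_Ne\,\dv V\,d\vol=h^2\int_\Sigma fu'\dv V\,dS-h^2\int_Nu'\,T_t(du,d\dv V)\,d\vol .
\]
By \eqref{e:energy}, the right-hand side is $O(h^2\mathfrak n(t))$. Moreover, $\mathcal L_VT_t=-\mathsf B-it\mathcal L_V\mathsf B$. So \textit{ii)} of Lemma \ref{lem:model} and \eqref{e:energy} yield
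\[
\Big|h^2\int_N\mathsf B(du,du')\,d\vol\Big|\lesssim t\,\mathcal D(u)^{\frac12}\mathcal D(u')^{\frac12}+h^2\mathfrak n(t)\lesssim h^2\mathfrak n(t).
\]
In view of \eqref{i:derivative}, $\|\partial_t\mathcal N_t\|\lesssim\mathfrak n(t)$. Gronwall's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{e:main}]
By Theorem \ref{thm:tataru}, only the case $\kappa\ge0$ needs a proof. We apply Proposition \ref{prop:main} to $\mathfrak a_1$. If $\sigma=\infty$ we use \textit{i)}. If $\sigma<\infty$ we use \textit{ii)}, which applies because $|z-1|=\delta\mu^2$. With Lemma \ref{lem:gronwall}, both cases give $\mathfrak n(0)\lesssim h^{1-2\rho}$.

Let $u$ satisfy \eqref{p:quasimode}, so that also $\|h\,du\|\lesssim1$. Let $\chi$ be a cutoff which equals $1$ near $(y_0,0)$ and is supported where $\tilde g=g$. For $f\in L^2(\Sigma)$ put $v=u_0^f$. By Green's formula,
\begin{align*}
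h^2\int_\Sigma f\chi u\,dS=\mathfrak a_0(v,\chi u)
={}&-\int_M\chi v\,(h^2\Delta_g+1+ih)u\,d\vol\\
&+h^2\int_Mg^{-1}(d\chi,u\,dv-v\,du)\,d\vol .
\end{align*}
By \eqref{e:energy}, this is $O(h)(\|v\|+\|h\,dv\|)=O(h^{3/2}\mathfrak n(0)^{1/2})\|f\|_\Sigma$. Consequently $\|\chi u\|_\Sigma\lesssim(\mathfrak n(0)/h)^{1/2}\lesssim h^{-\rho}$. Finitely many such cutoffs cover $\Sigma$.
\end{proof}

\subsection{Complex scaling outside a convex obstacle}
The map $(y,r)\mapsto y+r\nu(y)$ identifies $N$ with $\overline\Omega$, and we let $\tilde g$ be the Euclidean metric. Regarding $L$ as an endomorphism, we have $\tilde g_r=g_0((I+rL)^2\cdot,\cdot)$.

Let $\overline{\mathcal O}\subset B(0,R)$. Choose a smooth convex function $\varphi_0$ with $\varphi_0=0$ on $[0,R]$ and $\varphi_0''=1$ on $[2R,\infty)$. Choose $\chi\in C_c^\infty(\R^n;[0,1])$ equal to $1$ on $B(0,3R)$, and put
\[
\varphi(x)=\tfrac12\chi(x)\dist(x,\mathcal O)^2+C_2\varphi_0(|x|).
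\]
If $C_2\ge1$ is large, $\varphi$ is a convex $C^1$ function on $\R^n$. It is smooth on $\overline\Omega$ and positive in $\Omega$, and $\varphi''\gtrsim I$ for $|x|\ge2R$. Define
\[
T=(I+i\varphi'')^{-2},\qquad J=\det(I+i\varphi'').
\]

\begin{lem}\label{lem:scaling}
The pair $(T,J)$ is dissipative. Let $\lambda\ne0$, $|\arg\lambda|\le\pi/8$, and let $u$ be outgoing. Then there is $u_*\in H^1(\Omega)$, equal to $u$ on $\Sigma$, which satisfies \eqref{i:weak} with $z=h^2\lambda^2$ and $f=-\partial_\nu u$. If $u$ and $\partial_\nu u$ both vanish on $\Sigma$, then $u=0$.
\end{lem}

\begin{proof}
By the spectral theorem, $\mathsf D=2\varphi''(I+(\varphi'')^2)^{-2}\sim\varphi''$ and
\[
|(T-I)(\xi,\xi')|\lesssim\varphi''(\xi)^{\frac12}\varphi''(\xi')^{\frac12}.
\]
The Hessian of $r^2/2$ takes the value $\xi_r^2+r\inp{L(I+rL)^{-3}\eta}{\eta}$ on $\xi$. Also
\[
|\xi|^2-|\eta|^2=\xi_r^2+\inp{((I+rL)^{-2}-I)\eta}{\eta}=O(\xi_r^2+r\kappa).
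\]
These facts give \eqref{a:1}--\eqref{a:3}, once $r_0$ is so large that $r\ge r_0$ implies $|x|\ge2R$. The boundedness conditions are clear.

Let $u=R_0(\lambda)F$ near infinity. The distribution $\mathbf 1_\Omega u-R_0(\lambda)F$ has compact support, so it is reproduced by $R_0(\lambda)(-\Delta-\lambda^2)$. This gives Green's representation
\begin{equation}\label{i:green}
u(x)=\int_\Sigma\big(u(y')\partial_{\nu(y')}G(x-y')-G(x-y')\partial_\nu u(y')\big)\,dS(y'),\quad x\in\Omega,
\end{equation}
where $G(x)=c_n(\lambda/|x|)^{\frac{n-2}2}H^{(1)}_{\frac{n-2}2}(\lambda|x|)$. The last assertion of the lemma follows.

Replace $|x-y'|$ in \eqref{i:green} by the principal square root of $(Z-y')\cdot(Z-y')$. We obtain a holomorphic solution $\tilde u$ of $(\Delta_Z+\lambda^2)\tilde u=0$ on the open set
\[
\{Z\in\C^n:\ (Z-y')\cdot(Z-y')\notin(-\infty,0]\text{ for all }y'\in\Sigma\}.
\]
This set contains $Z=x+i\nabla\varphi(x)$ for every $x\in\Omega$, because convexity gives
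\[
\im\,(Z-y')\cdot(Z-y')=2\nabla\varphi(x)\cdot(x-y')\ge2\varphi(x)>0 .
\]
Put $u_*(x)=\tilde u(x+i\nabla\varphi(x))$. The change of variables formula for the Laplacian gives $\dv(JT\nabla u_*)+\lambda^2Ju_*=0$ in $\Omega$. As $|x|\to\infty$, the square root is $(1+iC_2)|x|+O(1)$. Since $\im(\lambda(1+iC_2))>0$, the functions $u_*$ and $\nabla u_*$ decay exponentially.

It remains to study $u_*$ near $\Sigma$, where $u_*(y+r\nu)=\tilde u(y+(1+i)r\nu)$. For $Z=y+\zeta\nu(y)$,
\[
(Z-y')\cdot(Z-y')=|y-y'|^2+2\zeta\,\nu(y)\cdot(y-y')+\zeta^2,\qquad\nu(y)\cdot(y-y')\ge0 .
\]
If $|\arg\zeta|\le\pi/3$, the three summands lie in the sector between the rays of argument $0$ and $2\arg\zeta$. So their sum lies in that sector and has modulus at least $|\zeta|^2/2$. Hence $\partial_y^\gamma\tilde u(y+\zeta\nu(y))$ is holomorphic in $\zeta$ for $|\arg\zeta|\le\pi/3$, and is $O(|\zeta|^{-m_\gamma})$ as $\zeta\to0$, for some $m_\gamma\ge0$.

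Subtract from this function its Taylor polynomial of degree $l-1$ along the positive axis. The difference is $O(|\zeta|^{-m_\gamma})$ in the sector and $O(\zeta^l)$ on the axis. We apply the two constants theorem on dyadic pieces of $\{0\le\arg\zeta\le\pi/3\}$. It shows that the difference is $O(|\zeta|^{\vartheta l-m_\gamma})$ for $0\le\arg\zeta\le7\pi/24$, where $\vartheta>0$ is absolute. Since $l$ is arbitrary, the Taylor series is an asymptotic expansion in this smaller sector, uniformly in $y$. By Cauchy's estimates it can be differentiated along $\arg\zeta=\pi/4$.

Thus $u_*\in C^\infty(\overline\Omega)$, with $u_*=u$ and $\partial_\nu u_*=(1+i)\partial_\nu u$ on $\Sigma$. On $\Sigma$ we have $\varphi''=\nu\otimes\nu$, and therefore $JT\nabla u_*\cdot\nu=\partial_\nu u$. Integration by parts gives \eqref{i:weak}.
\end{proof}

\begin{proof}[Proof of i) and ii) in Theorem \ref{thm:obstacle}]
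Let $\lambda\in\mathcal R$ and $h=1/\re\lambda$. If $c$ is small and $C$ is large, then $|h^2\lambda^2-1|\le c_0\mu^2$. So \eqref{e:coercive} applies to $u_*$ for every outgoing $u$.

Under the Dirichlet condition, \eqref{e:coercive} gives $u_*=0$, and then $\partial_\nu u=0$ on $\Sigma$ by \eqref{i:weak}. Under the Robin condition, it gives $\|u\|_\Sigma\lesssim w\|\alpha\|_\infty\|u\|_\Sigma$. Since $w\to0$, again $u=\partial_\nu u=0$ on $\Sigma$. In both cases $u=0$, which proves \textit{i)}. Part \textit{ii)} is the bound $\|u\|_\Sigma\lesssim w\|\partial_\nu u\|_\Sigma$.
\end{proof}

\section{Proof of Proposition \ref{prop:main}}\label{sec:coercive}

\subsection{Removing the density}
Let $m$ be a smooth positive density which equals $dr\,dS$ for $r\le3r_0$ and $d\vol$ for large $r$. From now on, norms on $N$ and $\mathcal D$ are computed with $m$. This changes them only by bounded factors. Write $J\,d\vol=\varrho^2dm$, and set
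\[
a(u,v)=\int_N\big(h^2T(du,d\bar v)-u\bar v\big)\,dm .
\]
With $\ell=d\log\varrho$, we have
\[
\varrho^2T\big(d(u/\varrho),d(v/\varrho)\big)=T(du,dv)-T(\ell,d(uv))+T(\ell,\ell)uv .
\]
We integrate the middle term by parts. It follows that if $u$ solves \eqref{i:weak}, then $u_1=\varrho u$ satisfies
\begin{equation}\label{e:reduced}
\Big|a(u_1,v)+(1-z)\inp{u_1}{v}-h^2\int_\Sigma\varrho^{-1}f\bar v\,dS\Big|
\lesssim h^2\big(\|u_1\|\|v\|+\|u_1\|_\Sigma\|v\|_\Sigma\big)
\end{equation}
for all $v\in H^1(N)$. Also, by \eqref{a:1} and the trace inequality on $[0,h/s]$,
\begin{equation}\label{e:trace}
hs\|v\|_\Sigma^2\lesssim\mathcal D(v)+s^2\|v\|^2,\qquad s\gtrsim h^{1/2}.
\end{equation}

To prove \textit{i)}, take $v=u_1$ in \eqref{e:reduced} and consider imaginary parts. We get
\[
\mathcal D(u_1)+\im z\,\|u_1\|^2\lesssim h^2\big(\|f\|_\Sigma\|u_1\|_\Sigma+\|u_1\|^2+\|u_1\|_\Sigma^2\big).
\]
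By \eqref{e:trace} with $s=(\im z)^{1/2}$, the last two terms can be absorbed, and \textit{i)} follows.

\subsection{The coercive estimate}
Suppose now that $\Sigma$ is admissible. Let $A=-h^2\Delta_{g_0}$. For a smooth nonnegative quadratic form $\mathsf k$ on $T^*\Sigma$, we write $\mathsf k[v]=h^2\int_\Sigma\mathsf k(dv,d\bar v)\,dS$. The order of contact enters through the following proposition, which is proved in the next subsection.

\begin{prop}\label{prop:tangential}
There are operators $Q$ and $E\ge0$, bounded on $L^2(\Sigma)$ uniformly in $h$, such that $Q$ is bounded on $H^1(\Sigma)$ and, for $v\in H^1(\Sigma)$,
\begin{align}
\mu^2\|v\|_\Sigma^2&\lesssim\re\inp{(A-1)v}{Qv}+\mu^2\inp{Ev}{v},\label{e:ta}\\
\eps\inp{Ev}{v}&\lesssim\kappa[v]+h^{\frac12}\|v\|_\Sigma^2,\label{e:tb}\\
\mathsf k[Qv]&\lesssim\mathsf k[v]+h^{\frac54}\|v\|_\Sigma^2 .\label{e:tc}
\end{align}
The last estimate is uniform for $\mathsf k\ge0$ in bounded subsets of $C^\infty$.
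\end{prop}

\begin{proof}[Proof of ii) in Proposition \ref{prop:main}]
Put $\tn v^2=\mathcal D(v)+\mu^2\|v\|^2$. Choose real smooth functions of $r$ with $\chi_1^2+\chi_2^2=1$, where $\chi_1=1$ for $r\le r_0$ and $\chi_1=0$ for $r\ge2r_0$. Letting $Q$ act in $y$, define
\[
\mathcal Qv=\chi_1^2Qv-\chi_2^2v,\qquad v\in H^1(N).
\]
By \eqref{a:1}, $\mathsf D(\xi)\sim\xi_r^2+\mathsf D(\eta)$ for $r\le3r_0$. Applying \eqref{e:tc} to the form $\eta\mapsto\mathsf D(\eta)$ for each $r$, we find
\begin{equation}\label{e:DQ}
\mathcal D(\chi_1^2Qv)+\mathcal D(\chi_2^2v)\lesssim\mathcal D(v)+h^{\frac54}\|v\|^2 .
\end{equation}
In particular $\tn{\mathcal Qv}\lesssim\tn v$. Clearly also $\|\mathcal Qv\|_\Sigma\lesssim\|v\|_\Sigma$.

If $v'$ is supported in $r\le3r_0$, then \eqref{a:2} gives
\begin{equation}\label{e:collar}
\Big|a(v,v')-\int\inp{(A-1)v}{v'}\,dr\Big|\lesssim\mathcal D(v)^{\frac12}\mathcal D(v')^{\frac12}.
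\end{equation}
By \eqref{a:3}, $a(v,-\chi_2^2v)=\|\chi_2v\|^2+O(\mathcal D(v)+h^2\|v\|^2)$. We add to this the estimate \eqref{e:collar} with $v'=\chi_1^2Qv$. Using \eqref{e:ta} and \eqref{e:DQ}, we obtain
\begin{equation}\label{e:almost}
\mu^2\|v\|^2\lesssim|a(v,\mathcal Qv)|+\mathcal D(v)+h^{\frac54}\|v\|^2+\mu^2\int_0^{2r_0}\inp{Ev}{v}\,dr .
\end{equation}

We split the last integral at $r=w$. For $r\ge w$ we have $\mu^2/\eps\lesssim r$ by \eqref{e:scales}. So \eqref{e:tb} and \eqref{a:1} give
\[
\mu^2\int_w^{2r_0}\inp{Ev}{v}\,dr\lesssim\mathcal D(v)+\eps^{-1}h^{\frac12}\mu^2\|v\|^2 .
\]
For $r\le w$ we compare $E^{1/2}v(r)$ with $E^{1/2}v(r+w)$. Since $E$ is bounded and $\mu w=h$,
\[
\mu^2\int_0^w\inp{Ev}{v}\,dr\lesssim\mu^2\int_w^{2w}\inp{Ev}{v}\,dr+\int_0^{2w}\|h\partial_rv\|_\Sigma^2\,dr .
\]
Hence the last term of \eqref{e:almost} is $O(\mathcal D(v))+o(\mu^2)\|v\|^2$. Moreover $h^{5/4}=o(\mu^2)$ and $\mathcal D(v)=-\im a(v,v)$. We conclude that
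\[
\tn v^2\lesssim|a(v,v)|+|a(v,\mathcal Qv)| .
\]

Now take $v=u_1$, and use \eqref{e:reduced} with the test functions $u_1$ and $\mathcal Qu_1$. By \eqref{e:trace} with $s=\mu$, we have $h^2\|u_1\|_\Sigma^2\lesssim w\tn{u_1}^2$. Therefore
\[
\tn{u_1}^2\lesssim h^2\|f\|_\Sigma\|u_1\|_\Sigma+(c_0+o(1))\tn{u_1}^2 .
\]
For small $c_0$ the last term is absorbed. Since $\tn{u_1}\sim\tn u$, another application of \eqref{e:trace} gives \eqref{e:coercive}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:tangential}}
We use the semiclassical calculus on $\Sigma$ for symbols with support in a fixed compact set and with $|\partial^\gamma b|\le C_\gamma h^{-|\gamma|/4}$; see \cite[Chapters 4 and 14]{Zwo12} and \cite[Section 3.1]{DG14}. We call this class $S_{1/4}$, and fix a quantization $\Op$ which is self-adjoint on real symbols. The following facts are standard.
\begin{itemize}
\item Operators in the class are uniformly bounded on $L^2$. Products have the product symbol modulo $O(h^{1/2})$, so commutators are $O(h^{1/2})$.
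\item If $b\ge0$, then $\Op(b)\ge-Ch^{1/2}$ (the sharp G\aa rding inequality).
\item If $P$ is a semiclassical differential operator with smooth principal symbol $p$, then $h^{-3/4}[P,\Op(b)]$ is in the class, and $i[P,\Op(b)]=h\Op(H_pb)+O(h^{5/4})$.
\end{itemize}

Extend $\Phi_t$ homogeneously to $T^*\Sigma\setminus0$, so that it is the Hamilton flow of $|\eta|$. Put
\[
b=\beta\big(\eps^{-1}\kappa(y,\eta/|\eta|)\big),\qquad\bar b=\int_0^1b\circ\Phi_{\delta s}\,ds .
\]
Since $\kappa\ge0$, we have $|\partial\kappa|\lesssim\kappa^{1/2}$ on compact sets. Also $|\beta^{(j)}(s)|\lesssim(1+s)^{-j}$. The chain rule now gives $|\partial^\gamma b|\lesssim\eps^{-|\gamma|/2}\le h^{-|\gamma|/4}$ for $|\eta|\sim1$.

Take $\psi\in C_c^\infty((1/2,2);[0,1])$ equal to $1$ near $1$. In symbols we abbreviate $\psi(|\eta|^2)$ to $\psi$. Define
\[
q=\psi\,|\eta|^{-1}\int_0^1(1-s)\,b\circ\Phi_{\delta s}\,ds\in S_{1/4},
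\]
and
\[
Q=i\Op(q)+(A-1)(A+1)^{-1},\qquad E=\Op(\psi b)+C_3h^{\frac12},
\]
where $C_3$ is so large that $E\ge0$. These operators have the stated boundedness properties. By density, it suffices to prove the three estimates for smooth $v$.

\subsubsection*{Proof of \eqref{e:ta}}
Integration by parts in $s$ gives $H_{|\eta|^2}q=2\delta^{-1}\psi(\bar b-b)$. Since $h/\delta=\mu^2$,
\begin{align*}
\re\inp{(A-1)v}{i\Op(q)v}&=\tfrac12\inp{i[A,\Op(q)]v}{v}\\
&=\mu^2\inp{\Op(\psi\bar b-\psi b)v}{v}+O(h^{\frac54})\|v\|_\Sigma^2 .
\end{align*}
By Lemma \ref{lem:average} and G\aa rding's inequality, $\Op(\psi\bar b)\ge c\psi(A)-Ch^{1/2}$. So the right-hand side of \eqref{e:ta} is at least
\[
\mu^2\inp{\big(c\psi(A)+(A-1)^2(A+1)^{-1}\big)v}{v}-o(\mu^2)\|v\|_\Sigma^2 .
\]
The function $c\psi(s)+(s-1)^2/(s+1)$ has a positive lower bound on $[0,\infty)$. This proves \eqref{e:ta}.

\subsubsection*{Proof of \eqref{e:tc}}
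Let $K$ be the differential operator with $\inp{Kv}{v}=\mathsf k[v]$. Let $B$ be one of the self-adjoint operators $\Op(q)$, $(A+1)^{-1}$ and $\psi_1(A)$, where $\psi_1\in C_c^\infty(\R)$ is real. In each case $\|B\|\lesssim1$ and $\|[B,[B,K]]\|\lesssim h^{5/4}$. So the nonnegative function $\mathsf f(t)=\mathsf k[e^{itB}v]$ satisfies $|\mathsf f''|\lesssim h^{5/4}\|v\|_\Sigma^2$, and hence
\[
\mathsf f(t)\le\mathsf f(t)+\mathsf f(-t)\le2\mathsf k[v]+Ct^2h^{\frac54}\|v\|_\Sigma^2 .
\]
Write $B=\int\phi(t)e^{itB}dt$, where $\phi$ is a fixed Schwartz function such that $\int\phi(t)e^{its}dt=s$ on an interval containing the spectrum of $B$. By Minkowski's inequality,
\begin{equation}\label{e:KB}
\mathsf k[Bv]\lesssim\mathsf k[v]+h^{\frac54}\|v\|_\Sigma^2 .
\end{equation}
Since $Q=i\Op(q)+1-2(A+1)^{-1}$, this proves \eqref{e:tc}.

\subsubsection*{Proof of \eqref{e:tb}}
Let $\psi_1\in C_c^\infty((0,\infty))$ equal $1$ on $\supp\psi$. Since $\beta(s)\le s$, the symbol $2\psi_1^2\kappa-\eps\psi b\in S_{1/4}$ is nonnegative. The sharp G\aa rding inequality gives
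\[
\eps\inp{Ev}{v}\le2\kappa[\psi_1(A)v]+Ch^{\frac12}\|v\|_\Sigma^2 .
\]
Now \eqref{e:tb} follows from \eqref{e:KB} with $\mathsf k=\kappa$. This completes the proof of Proposition \ref{prop:tangential}.

\section{On the optimality of the trace and scattering estimates}\label{sec:optimal}

\subsection{Wave packets along the boundary}
Fix $\varpi\in S^*\Sigma$, and write $\kappa(t)=\kappa(\Phi_t\varpi)$. Let $y=(t,y')$ be Fermi coordinates on $\Sigma$ about a short piece of the corresponding geodesic. When $n=2$ the variable $y'$ is absent. In the coordinates $(t,y',r)$,
\begin{equation}\label{i:fermi}
g^{tt}=1-2r\kappa(t)+O(r^2+|y'|^2),\qquad g^{ty'}=O(r+|y'|).
\end{equation}
Let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$ and have small support.

Suppose first that $\kappa\ge0$ and $\sigma(\varpi)\ge k$, where $1\le k<\infty$. As in \cite{OR24}, we use a packet whose length is the critical time. Put
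\[
\delta_k=h^{\frac1{2k+1}},\quad\mu_k=\delta_k^k,\quad w_k=\delta_k^{k+1},\quad
U=e^{it/h}\chi(t/\delta_k)\chi(|y'|/w_k)\chi(r/w_k).
\]
Then $\partial_\nu U=0$ on $\Sigma$, and $\|U\|^2\sim w_k\|U\|_\Sigma^2$. On the support of $U$ we have $r\kappa(t)\lesssim w_k\delta_k^{k-1}=\mu_k^2$. Also $h/\delta_k=h^2/w_k^2=\mu_k^2$ and $w_k^2\le h\le\mu_k^2$. Hence \eqref{i:fermi} gives
\begin{equation}\label{e:packet}
\begin{aligned}
\|(h^2\Delta_g+1)U\|+\|(A-1)U\|&\lesssim\mu_k^2\|U\|,\\
\|h\partial_rU\|^2+\int r\,\kappa[U]\,dr&\lesssim\mu_k^2\|U\|^2 .
\end{aligned}
\end{equation}

Suppose next that $\kappa(0)<0$, and put $\alpha_0(t)=-2\kappa(t)$. Let $-\omega_1$ be the first zero of $\Ai'$, and let $2\vartheta'=\omega_1\alpha_0^{2/3}$. Define
\[
U=e^{i(t-h^{2/3}\vartheta(t))/h}\Ai\big(h^{-\frac23}\alpha_0(t)^{\frac13}r-\omega_1\big)\chi(t)\chi(|y'|/h^{\frac12})\chi(r).
\]
The Airy factor is a Neumann eigenfunction of $-h^2\partial_r^2+\alpha_0r$ with eigenvalue $\omega_1(h\alpha_0)^{2/3}$. This eigenvalue is cancelled by $(1-h^{2/3}\vartheta')^2-1$, up to $O(h^{4/3})$. By \eqref{i:fermi} and the decay of $\Ai$, all other terms contribute $O(h)$. Thus
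\[
\|(h^2\Delta_g+1)U\|\lesssim h\|U\|,\qquad\|U\|^2\sim h^{\frac23}\|U\|_\Sigma^2 .
\]

\subsection{Optimality of Theorem \ref{thm:main}}
In both cases we have a function $U$ in the domain of $\Delta_N$ such that
\begin{equation}\label{e:both}
\|(h^2\Delta_g+1)U\|\lesssim h\delta_*^{-1}\|U\|,\qquad\|U\|_\Sigma^2\gtrsim\delta_*^{-1}h^{-2\rho_*}\|U\|^2 .
\end{equation}
Here $(\delta_*,\rho_*)=(\delta_k,\frac k{4k+2})$ in the first case and $(1,\frac13)$ in the second.

Suppose that \eqref{e:cluster} holds with an exponent $s\in[0,1/2)$. Let $m_j=1+\delta_*|j-h^{-1}|$ for $j\ge1$. By the first estimate in \eqref{e:both} and the spectral theorem, $\sum_jm_j^2\|\Pi_jU\|^2\lesssim\|U\|^2$. The Cauchy-Schwarz inequality gives
\[
\|U\|_\Sigma^2\lesssim\Big(\sum_jj^s\|\Pi_jU\|\Big)^2\lesssim\sum_jj^{2s}m_j^{-2}\,\|U\|^2\lesssim\delta_*^{-1}h^{-2s}\|U\|^2 .
\]
Comparison with \eqref{e:both} shows that $s\ge\rho_*$. When $\kappa\ge0$, we take $k=\sigma$ if $\sigma<\infty$, and let $k\to\infty$ otherwise. In all cases $s\ge\rho$. Since \eqref{e:main} with any exponent implies \eqref{e:cluster} with the same exponent, the proof of Theorem \ref{thm:main} is complete.

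\subsection{Optimality of Theorem \ref{thm:obstacle}}

\begin{proof}[Proof of iii)]
Let $\lambda=1/h$ be real, and put $\mathfrak n=\|\mathcal N(\lambda)\|$. Let $U$ be the packet in \eqref{e:packet}, with $k=\sigma$ if $\sigma<\infty$ and with $k$ large otherwise. Then $\mu\lesssim\mu_k$. Near $\Sigma$, the pair of Lemma \ref{lem:scaling} satisfies $\mathsf D(\xi)\sim\xi_r^2+r\kappa$, so $\mathcal D(U)\lesssim\mu_k^2\|U\|^2$.

Let $u$ be the outgoing solution with $-\partial_\nu u=U$ on $\Sigma$, and put $u_1=\varrho u_*$. By \eqref{e:coercive}, $\tn{u_1}^2\lesssim h^2\mathfrak n\|U\|_\Sigma^2$. We apply \eqref{e:reduced} with $v=U$ and $z=1$. The function $\varrho$ is constant on $\Sigma$. Also $\|u_1\|_\Sigma\lesssim\mathfrak n\|U\|_\Sigma$, where $\mathfrak n=o(1)$ by \textit{ii)}, so the boundary error can be absorbed. Using \eqref{e:collar} and \eqref{e:packet}, we obtain
\[
h^2\|U\|_\Sigma^2\lesssim\mu_k^2\|u_1\|\|U\|+\mu_k\mathcal D(u_1)^{\frac12}\|U\|
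\lesssim\mu_k^2\mu^{-1}h\,\mathfrak n^{\frac12}w_k^{\frac12}\|U\|_\Sigma^2 .
\]
Hence $\mathfrak n\gtrsim w_k\mu^2/\mu_k^2$. If $\sigma<\infty$, this is $h^{1-2\rho}$. If $\sigma=\infty$, it is comparable to $h^{(k+2)/(2k+1)}$, and the exponent tends to $1/2$ as $k\to\infty$.
\end{proof}

\begin{proof}[Proof of iv)]
We use the maximum principle, in the spirit of Tang-Zworski \cite{TZ98}. Suppose that such a constant $C'$ exists. For large $\lambda_0>0$, put $\tau=\lambda_0^a/\log\lambda_0$ and consider the half disc
\[
\{|\lambda-\lambda_0-i\tau|\le\lambda_0^a/2,\ \im\lambda\le\tau\}.
\]
On its diameter, Lemma \ref{lem:scaling} and \textit{i)} of Proposition \ref{prop:main}, with $h=1/\re\lambda$, give $\|\mathcal N(\lambda)\|\lesssim(\lambda_0\tau)^{-1/2}$. On its arc, $\log\|\mathcal N(\lambda)\|\le C\log\lambda_0$ by assumption. The harmonic measure of the arc, seen from $\lambda_0$, is $O(1/\log\lambda_0)$. Since $\log\|\mathcal N\|$ is subharmonic,
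\[
\|\mathcal N(\lambda_0)\|\lesssim(\lambda_0\tau)^{-\frac12}=\lambda_0^{-\frac{1+a}2}(\log\lambda_0)^{\frac12}.
\]
On the other hand, \textit{iii)} gives $\|\mathcal N(\lambda_0)\|\gtrsim\lambda_0^{-\frac12-\frac1{4\sigma+2}}$. As $a>\frac1{2\sigma+1}$, the two bounds are incompatible for large $\lambda_0$.
\end{proof}

\end{document}
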